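\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{Lem}{Lemma}
\newtheorem{Th}{Theorem}
\newtheorem{Assume}{Assumption}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pf}{\medskip\noindent{\it Proof:}\; }
\newcommand{\epf}{\hfill$\Box$\medskip}
\begin{document}

\begin{center}
\bf{\Large The Exact Depth of Semi-Classical Inverse Scattering at a Fixed Energy}
\end{center}

\noindent
Claude. Autonomous unpublished manuscript

\begin{abstract}
We compare the semi-classical scattering matrices of two smooth compactly supported potentials at one non-trapping energy. If $n\geq 3$ and the classically allowed region of one potential has a convex foliation, we prove that the difference of the matrices has the exact exponential order $e^{-2d/h}$. Here $d$ is the Agmon distance from the allowed region to the set where the potentials differ. Thus the scattering matrix, known with accuracy $e^{-2\delta/h}$, determines the potential inside the barrier to depth $\delta$ and no further. We assume no symmetry, no analyticity, and no sign for the difference. For arbitrary Lipschitz potentials in dimension $n\geq 2$, with wells and trapping allowed, we show that a finite exponential accuracy determines the potential everywhere.
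\end{abstract}

\section{Introduction and Statement of Results}

Let $P(h)=-h^{2}\Delta+V$, where $V$ is a real compactly supported potential on $\R^{n}$. Let $S(\lambda,h)$ be its scattering matrix at a fixed energy $\lambda>0$. We ask what the behavior of $S(\lambda,h)$ as $h\to0$ says about $V$. Classical trajectories stay in $\{V\leq\lambda\}$, and the rest of the potential is felt only through tunnelling. We determine how much of it can be recovered from data of a given accuracy.

\subsection{A Survey of Earlier Results}

Vainberg \cite{V} and Robert and Tamura \cite{RT2} expanded the scattering amplitude at a non-trapping energy as a sum over non-degenerate classical trajectories. Alexandrova \cite{A} removed the non-degeneracy condition by showing that the amplitude is a Fourier integral operator associated to the scattering relation. She deduced that it determines $V$ when $\lambda>\max V$ and the Jacobi metric $(\lambda-V)dx^{2}$ is simple.

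Nicoleau \cite{N2} recently replaced simplicity by a virial condition for $n\geq3$, still with $\lambda>\max V$. He used Ingremeau's description of $S$ on Gaussian states \cite{I} and the rigidity theorem of Stefanov, Uhlmann and Vasy \cite{SUV}. For a class of radial repulsive potentials with $\lambda<\max V$, he recovered $V$ in the allowed region. Arguments of this kind cannot go further: at a non-trapping energy, potentials with the same $(\lambda-V)_{+}$ have the same scattering matrix modulo $\mathcal{O}(h^{\infty})$, see \cite{N1,N2}.

At the other extreme, the exact scattering matrix for a single $h$ determines $V$, by a theorem of Novikov \cite{No}. This proof is very unstable as $h\to0$. The stability estimate of Nagayasu, Uhlmann and Wang \cite{NUW} for the corresponding boundary problem carries a factor $\exp(Ch^{-2})$, which is far beyond the tunnelling scale $\exp(C/h)$.

The model for an intermediate result is Simon's local Borg--Marchenko theorem \cite{Si}. Two potentials on the half-line agree on $[0,a]$ exactly when their Weyl functions at $-\tau^{2}$ agree to order $e^{-2a\tau}$. In several dimensions, Ikehata's enclosure method \cite{Ik} reads the distance to an inclusion from an exponential rate, under sign conditions. Belishev's boundary control method \cite{Be} needs no sign condition, but it needs a wave equation. In our problem $1/h$ is the frequency for the equation $(\lambda-V)\partial_{t}^{2}u=\Delta u$, which changes type on $\{V=\lambda\}$.

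\subsection{Statement of Main Theorem}

Let $V_{1},V_{2}\in C_{c}^{\infty}(\R^{n};\R)$. Let $S_{j}(\lambda,h)$ be the scattering matrices and $p_{j}=|\xi|^{2}+V_{j}(x)$ the symbols. We make two assumptions.

\begin{Assume}\label{a1}
There is $\psi\in C^{\infty}(\R^{n};\R)$, tending to $+\infty$ at infinity, such that $V_{1}<\lambda$ on $\{\psi>0\}$, $V_{1}>\lambda$ on $\{\psi<0\}$, $d\psi\neq0$ on $\{\psi\geq0\}$, and
\[
p_{1}=\lambda,\quad H_{p_{1}}\psi=0\quad\Longrightarrow\quad H_{p_{1}}^{2}\psi>0.
\]
\end{Assume}

\begin{Assume}\label{a2}
The energy $\lambda$ is non-trapping for $V_{2}$.
\end{Assume}

Assumption \ref{a1} is the convex foliation condition of \cite{SUV}, imposed on the allowed region $\mathcal{A}=\{\psi\geq0\}$. It permits conjugate points, and it does not restrict the shape of $V_{1}$ inside the barrier $\{\psi<0\}$. It holds for $V_{1}=v(|x|)$ if $\{V_1>\lambda\}$ is a ball of radius $r_{0}$ and $(r^{2}(\lambda-v))'>0$ for $r\geq r_{0}$. It then also holds for all small perturbations of $V_1$.

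The Agmon distance from $\mathcal{A}$ to a point $x$ is
\[
d_{1}(x)=\inf_{\gamma}\int_{\gamma}(V_{1}-\lambda)_{+}^{1/2}\,|dx|,
\]
where $\gamma$ runs over the paths from $\mathcal{A}$ to $x$.

\medskip
\noindent
{\bf Main Theorem.}
{\em Let $n\geq3$, let Assumptions 1 and 2 hold, and let $V_{1}\neq V_{2}$. Then
\begin{equation}\label{main}
\limsup_{h\to0}\,h\log\|S_{1}(\lambda,h)-S_{2}(\lambda,h)\|=-2d,\qquad d=\min_{\supp(V_{1}-V_{2})}d_{1}.
\end{equation}
Equivalently, for every $\delta>0$ the following two statements are equivalent:

{\rm(a)} $\|S_{1}(\lambda,h)-S_{2}(\lambda,h)\|=\mathcal{O}(e^{-2\delta'/h})$ for every $\delta'<\delta$;

{\rm(b)} $V_{1}=V_{2}$ on $\{d_{1}<\delta\}$.}
\medskip

The inequality $\leq$ in \eqref{main} is Agmon's estimate. The content of the theorem is the reverse inequality. However $V_{1}-V_{2}$ oscillates, and however flat it is at the edge of its support, its contribution to tunnelling cannot cancel.

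The same tools give two results with no geometric assumption, for Lipschitz potentials and all $n\geq2$.
\begin{itemize}
\item At every energy, with any wells and any trapping, the left side of \eqref{main} is at least $-\kappa$ when $V_{1}\neq V_{2}$. The constant $\kappa$ depends only on $n$, $\lambda$ and a priori bounds. Moreover, accuracy $e^{-\kappa/h}$ for $h\in[h_{0}/2,h_{0}]$ determines $V$ up to $\mathcal{O}(h_{0})$ in $L^{2}$ (Theorem \ref{ttrap}).
\item If $\lambda>\max V_{j}$ for $j=1,2$, then \eqref{main} holds with $d=0$ (Theorem \ref{tabove}).
\end{itemize}
We do not determine the best $\kappa$. Nor do we know whether Assumption \ref{a1} can be weakened to non-trapping.

The proof treats three regions in turn. The allowed region is recovered from the scattering relation. Inside the barrier, the equation is a wave equation in imaginary time, and boundary control applies. The main difficulty is the turning surface between them, where neither argument works. There we construct solutions which depend holomorphically on $z=h^{-2}$ in a large disc and have controlled growth. They carry the information from large $z$ to $z=0$, where the problem becomes linear.

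Section \ref{sprel} contains the analytic tools, including these families of solutions. Section \ref{sgeom} draws the consequences of the two assumptions. We prove the Main Theorem in Section \ref{sproof}, and the two further results in Section \ref{sappl}.

\subsection{Notation}

Replacing $V$ by $V/\lambda$ and $h$ by $h/\sqrt{\lambda}$, we assume from now on that $\lambda=1$. We write
\[
k=1/h,\qquad \rho_{j}=1-V_{j},\qquad L_{j}(z)=-\Delta-z\rho_{j},
\]
so that $P_{j}(h)-1=h^{2}L_{j}(k^{2})$. Both potentials are supported in the open ball $B_{R}$ centered at $0$, and $k$ is large unless stated otherwise. The pairing $\langle u,v\rangle=\int uv$ is bilinear. Norms are $L^{2}$ norms or operator norms on $L^{2}$, and $\one_{X}$ is the indicator function of $X$. Constants $C$ may change from line to line and never depend on $k$.

We use Caccioppoli's inequality without comment. It bounds the gradient of a solution on a smaller set at the cost of a factor $Ck$, also in the presence of a weight $e^{\Phi}$ with $|\nabla\Phi|\leq Ck$.

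\section{Preliminaries}\label{sprel}

In this section $n\geq 2$, the potentials are real and Lipschitz, and Assumptions \ref{a1} and \ref{a2} are not used.

\subsection{Representation of the Scattering Amplitude}

Let $G_{j}$ be the outgoing inverse of $L_{j}(k^{2})$, and let $G_{0}$ be that of $-\Delta-k^{2}$. These operators have symmetric kernels, and $G_{0}$ is uniformly bounded from $L^{2}_{comp}$ to $L^{2}_{loc}$. We put $W=G_{1}-G_{2}$. For compactly supported $f_{1},f_{2}$, the resolvent identity gives
\begin{equation}\label{res}
\langle Wf_{2},f_{1}\rangle=-k^{2}\int(V_{1}-V_{2})\,G_{1}f_{1}\,G_{2}f_{2}.
\end{equation}
If $\chi\in C_{c}^{\infty}$ and $L_{j}(k^{2})u=0$ near $\supp\chi$, then
\begin{equation}\label{cut}
\chi u=G_{j}[-\Delta,\chi]u.
\end{equation}

A {\it free wave} is an $L^{2}$ solution of $(\Delta+k^{2})v=0$ in a ball. An example is
\[
Eg(x)=\int_{\mathbb{S}^{n-1}}e^{ikx\cdot\omega}g(\omega)\,d\omega .
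\]
For a free wave $v$ in $B_{R}$, the function $u_{j}[v]=v-k^{2}G_{j}V_{j}v$ solves $L_{j}(k^{2})u=0$ in $B_{R}$. We set
\[
\mathcal{B}(v_{1},v_{2})=k^{2}\int(V_{1}-V_{2})\,u_{1}[v_{1}]\,u_{2}[v_{2}],
\]
and we let $\beta$ be the norm of this form on the free waves in $L^{2}(B_{R})$.

The stationary formula for the scattering matrix reads
\[
S_{j}=I+c\,k^{n-2}E^{*}(k^{2}V_{j}-k^{4}V_{j}G_{j}V_{j})E,
\]
with $c=c(n)\neq0$; see \cite[Chapter 3]{DZ}. Together with the resolvent identity, it gives
\begin{equation}\label{SB}
\|S_{1}-S_{2}\|=|c|\,k^{n-2}\sup_{\|g_{1}\|=\|g_{2}\|=1}|\mathcal{B}(Eg_{1},Eg_{2})|.
\end{equation}

\begin{Lem}\label{lherg}
Let $\Lambda\geq4R$. For every free wave $v$ in $B_{4R}$ with $\|v\|_{L^{2}(B_{4R})}\leq 1$ there is $g$ such that $\|Eg\|_{L^{2}(B_{R})}\leq1$ and
\[
\|v-Eg\|_{L^{2}(B_{R})}\leq(e/4)^{\Lambda k},\qquad\|g\|\leq C(\Lambda k)^{C}(\Lambda/4R)^{\Lambda k}.
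\]
\end{Lem}

\pf Expand $v=\sum v_{l}$, where $v_{l}=(k|x|)^{1-n/2}J_{\nu}(k|x|)Y_{l}(x/|x|)$. Here $Y_{l}$ is a spherical harmonic of degree $l$ and $\nu=l+n/2-1$. The $v_{l}$ are orthogonal on every ball $B_{r}$, and $v_{l}=E(c_{l}Y_{l})$ with $|c_{l}|=(2\pi)^{-n/2}$. Moreover
\[
\|v_{l}\|_{L^{2}(B_{r})}^{2}=k^{-n}\|Y_{l}\|^{2}\int_{0}^{kr}J_{\nu}(t)^{2}\,t\,dt .
\]
Let $Eg$ be the sum of the terms with $\nu\leq\Lambda k$. We use the bound $J_{\nu}(\nu)\geq c\nu^{-1/3}$ for $\nu\geq1/2$, and the inequality \cite[10.14.7]{DLMF}
\[
(t/\nu)^{\nu}J_{\nu}(\nu)\leq J_{\nu}(t)\leq e^{\nu}(t/\nu)^{\nu}J_{\nu}(\nu),\qquad0<t\leq\nu .
\]

If $\nu>\Lambda k$, then $J_{\nu}(t/4)\leq(e/4)^{\nu}J_{\nu}(t)$ for $t\leq4Rk$. This gives the first estimate.

If $0<\nu\leq\Lambda k$, put $t_{1}=\min(\nu,4Rk)$. On the interval $[t_{1}\nu/(\nu+1),t_{1}]$ we have $J_{\nu}\geq c\nu^{-1/3}(4R/\Lambda)^{\Lambda k}$. This bounds $\|Y_{l}\|$ in terms of $\|v_{l}\|_{L^{2}(B_{4R})}$. The case $\nu=0$ is clear, and the second estimate follows. \epf

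\begin{Lem}\label{lfar}
Let $\mathcal{S}$ be a bounded measurable subset of $\{|x|\geq4R\}$, and let $\Lambda\geq4R$. Then
\[
\|\one_{\mathcal{S}}W\one_{\mathcal{S}}\|\leq C(\Lambda k)^{C}(\Lambda/4R)^{2\Lambda k}\|S_{1}-S_{2}\|+C(e/4)^{\Lambda k}\beta .
\]
\end{Lem}

\pf If $f_{j}$ is supported in $\mathcal{S}$, then $v_{j}=G_{0}f_{j}$ is a free wave in $B_{4R}$ and $G_{j}f_{j}=u_{j}[v_{j}]$. By \eqref{res}, $\langle Wf_{2},f_{1}\rangle=-\mathcal{B}(v_{1},v_{2})$. Apply Lemma \ref{lherg} to $v_{1}$ and $v_{2}$, and use \eqref{SB}. \epf

The point of the choice $\Lambda=4R$ is that the first factor is then only polynomial in $k$.

\subsection{Holomorphic Families of Solutions}

Let $\Omega$ be a bounded open set. Let $\rho$ be real and Lipschitz, let $\Phi\in C^{\infty}(\overline{\Omega};\R)$, and put $L(z)=-\Delta-z\rho$. Then $e^{\Phi}L(z)e^{-\Phi}=X+Y$, where
\[
X=-\Delta-|\nabla\Phi|^{2}-\rho\Re z,\qquad Y=2\nabla\Phi\cdot\nabla+\Delta\Phi-i\rho\Im z .
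\]
The operator $X$ is symmetric and $Y$ is antisymmetric. Computing $[X,Y]$ gives the usual Carleman inequality: for $v\in C_{c}^{\infty}(\Omega)$ and $w=e^{\Phi}v$,
\begin{equation}\label{carl}
\begin{aligned}
\|e^{\Phi}L(z)v\|^{2}\geq{}&\|Xw\|^{2}+4\int\nabla^{2}\Phi(\nabla w,\nabla\bar{w})\\
&+\int\big(4\nabla^{2}\Phi(\nabla\Phi,\nabla\Phi)-\Delta^{2}\Phi\big)|w|^{2}\\
&-2|z|\int|\nabla\rho|\,|w|\,\big(|\nabla\Phi||w|+|\nabla w|\big).
\end{aligned}
\end{equation}

The next lemma turns a Carleman estimate which is uniform in $z$ into solutions which are holomorphic in $z$. It is an elementary relative of the $L^{2}$ theorems of H\"ormander \cite{Ho} and Skoda \cite{Sk}.

\begin{Lem}\label{lhol}
Suppose that $|\rho|\leq b$ on $\Omega$, and that
\[
m\|e^{\Phi}v\|\leq\|e^{\Phi}L(z)v\|\qquad\text{for }v\in C_{c}^{\infty}(\Omega),\ |z|\leq Z .
\]
Put $\gamma=bZ/m$. Then for every harmonic $\phi\in L^{2}(\Omega)$ there is a holomorphic map $z\mapsto u(z)\in L^{2}(\Omega)$, defined for $|z|<Z$, such that $L(z)u(z)=0$, $u(0)=\phi$, and
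\[
\|e^{-\Phi}u(z)\|\leq2e^{\gamma^{2}}\|e^{-\Phi}\phi\|\qquad\text{for }|z|\leq Z/2 .
\]
\end{Lem}

\pf Let $M$ be the integer part of $2\gamma^{2}$. Equip the unit disc with the probability measure proportional to $(1-|\zeta|^{2})^{M}dA(\zeta)$. Let $\mathcal{H}$ be the space of square integrable holomorphic functions on the disc with values in $L^{2}(\Omega)$, and let $\Pi$ be the orthogonal projection onto $\mathcal{H}$.

We have $\|\zeta^{j+1}\|^{2}/\|\zeta^{j}\|^{2}=(j+1)/(j+M+2)$. Hence
\[
\frac{\|(I-\Pi)\bar{\zeta}\zeta^{j}\|^{2}}{\|\zeta^{j}\|^{2}}=\frac{j+1}{j+M+2}-\frac{j}{j+M+1}\leq\frac{1}{M+2}.
\]
The functions $(I-\Pi)\bar{\zeta}\zeta^{j}$ are mutually orthogonal, by rotation invariance. So $\|(I-\Pi)\bar{\zeta}v\|^{2}\leq\|v\|^{2}/(M+2)$ for all $v\in\mathcal{H}$.

For a polynomial $v(\zeta)$ with coefficients in $C_{c}^{\infty}(\Omega)$, put
\[
Tv(\zeta)=e^{\Phi}L(Z\bar{\zeta})e^{-\Phi}v(\zeta).
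\]
By hypothesis $\|Tv\|\geq m\|v\|$. Also $(I-\Pi)Tv=-Z(I-\Pi)\bar{\zeta}\rho v$. Therefore
\[
\|\Pi Tv\|^{2}\geq\Big(m^{2}-\frac{b^{2}Z^{2}}{M+2}\Big)\|v\|^{2}\geq\frac{m^{2}}{2}\|v\|^{2}.
\]

Let $g=e^{-\Phi}\rho\phi$, viewed as a constant element of $\mathcal{H}$. By the Hahn--Banach theorem there is $w\in\mathcal{H}$ with $\|w\|\leq\sqrt{2}\|g\|/m$ such that $(w,Tv)=(g,v)$ for all $v$ as above. Testing with $v=\zeta^{j}\chi(x)$ shows that $L(Z\zeta)e^{\Phi}w(\zeta)=\rho\phi$ for every $\zeta$. Thus
\[
u(z)=\phi+ze^{\Phi}w(z/Z)
\]
solves $L(z)u=0$. The reproducing kernel gives $\|w(\zeta)\|\leq(1-|\zeta|^{2})^{-(M+2)/2}\|w\|$. For $|z|\leq Z/2$ we obtain
\[
\|e^{-\Phi}u(z)\|\leq\big(1+2^{-1/2}\gamma(4/3)^{\gamma^{2}+1}\big)\|e^{-\Phi}\phi\|\leq2e^{\gamma^{2}}\|e^{-\Phi}\phi\|.
\]
\epf

We shall use Lemma \ref{lhol} with $Z=32K^{2}$, so that $u(k^{2})$ is controlled for $|k|\leq4K$. By the two constants theorem there is an absolute $\theta\in(0,1)$ such that every $F$ holomorphic near that disc satisfies
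\begin{equation}\label{two}
|F(0)|\leq\Big(\sup_{[K,2K]}|F|\Big)^{\theta}\Big(\sup_{|k|\leq4K}|F|\Big)^{1-\theta}.
\end{equation}

\subsection{Laplace Transforms and Boundary Control}

The next two lemmas are known. The first is the device used in \cite{Si}, and the second is due to Belishev \cite{Be}. We recall the proofs.

\begin{Lem}\label{llap}
Let $F$ be holomorphic and polynomially bounded in $\Re\tau\geq1$. If $F(\tau)=\mathcal{O}(e^{-a\tau})$ as $\tau\to+\infty$, then the inverse Laplace transform of $F$ is supported in $[a,\infty)$.
\end{Lem}

\pf For large $C$, the function $\tau^{-C}e^{a\tau}F(\tau)$ is bounded on $[1,\infty)$ and on $\Re\tau=1$. By the Phragm\'en--Lindel\"of principle it is bounded in both quadrants. Now apply the Paley--Wiener theorem. \epf

\begin{Lem}\label{lbc}
Let $\Omega$ be bounded with smooth boundary, and let $q_{1},q_{2}\in C^{\infty}(\overline{\Omega})$ be positive. Let $\mathcal{N}_{j}(k)$ be the Dirichlet-to-Neumann map of $-\Delta+k^{2}q_{j}$ in $\Omega$. Suppose that for all $g_{1},g_{2}\in C^{\infty}(\partial\Omega)$,
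\[
\langle(\mathcal{N}_{1}(k)-\mathcal{N}_{2}(k))g_{1},g_{2}\rangle=\mathcal{O}(e^{-2Tk}),\qquad k\to+\infty .
\]
Then $q_{1}=q_{2}$ on $\Omega_{1}^{T}$, where $\Omega_{j}^{T}$ is the set of points of $\Omega$ at distance less than $T$ from $\partial\Omega$ in the metric $q_{j}dx^{2}$.
\end{Lem}

\pf For $f\in C_{c}^{\infty}(\partial\Omega\times(0,\infty))$, let $U_{j}^{f}$ solve $q_{j}\partial_{t}^{2}U=\Delta U$ with zero initial data and boundary value $f$. The Laplace transform of $\partial_{\nu}U_{j}^{f}$ is $\mathcal{N}_{j}(k)\hat{f}(k)$. By the energy estimate, the pairing in the hypothesis is holomorphic and polynomially bounded in $\Re k\geq1$. Lemma \ref{llap} gives $\partial_{\nu}U_{1}^{f}=\partial_{\nu}U_{2}^{f}$ for $t<2T$, first for products $f=a(t)g(x)$ and then for all $f$.

Let $\phi\in C^{\infty}(\overline{\Omega})$ be harmonic. By Green's formula, the two expressions
\[
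(\partial_{t}^{2}-\partial_{t'}^{2})\int_{\Omega}q_{j}U_{j}^{f}(t)\overline{U_{j}^{f}(t')},\qquad\partial_{t}^{2}\int_{\Omega}q_{j}U_{j}^{f}(t)\bar{\phi}
\]
depend only on $\phi$, $f$ and $\partial_{\nu}U_{j}^{f}$. Hence $\int q_{j}|U_{j}^{f}(T)|^{2}$ and $\int q_{j}U_{j}^{f}(T)\bar{\phi}$ do not depend on $j$.

By finite speed of propagation and Tataru's unique continuation theorem \cite{T}, the closure of $\{U_{j}^{f}(T)\}$ is exactly $L^{2}(\Omega_{j}^{T})$; see \cite{Be,KKL}. Therefore
\[
\int_{\Omega_{j}^{T}}q_{j}|\phi|^{2}=\sup_{f}\frac{|\int q_{j}U_{j}^{f}(T)\bar{\phi}|^{2}}{\int q_{j}|U_{j}^{f}(T)|^{2}}
\]
does not depend on $j$. By polarization, $q_{1}\one_{\Omega_{1}^{T}}-q_{2}\one_{\Omega_{2}^{T}}$ is orthogonal to all products of harmonic functions. These include Calder\'on's products
\begin{equation}\label{cal}
e^{-i(\xi+i\eta)\cdot x/2}\,e^{-i(\xi-i\eta)\cdot x/2}=e^{-i\xi\cdot x},\qquad\eta\perp\xi,\quad|\eta|=|\xi| .
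\end{equation}
So that function vanishes. \epf

\section{Scattering Geometry}\label{sgeom}

In this section and the next, the hypotheses of the Main Theorem are in force. We write $\Gamma=\{\psi=0\}$ for the turning surface. Assumption \ref{a1} at $\xi=0$ gives $\nabla V_{1}\cdot\nabla\psi<0$ on $\Gamma$.

Along a trajectory of $p_{1}$ at energy $1$, every critical point of $\psi$ is a strict minimum. So $\psi$ cannot attain a maximum on a compact invariant set, and the energy is non-trapping for $V_{1}$ as well as for $V_{2}$. By \cite{RT1}, for every ball $B$,
\begin{equation}\label{nt}
\|\one_{B}G_{j}\one_{B}\|\leq C/k,\qquad j=1,2 .
\end{equation}
Fix $t_{\infty}\geq3$ so large that $\mathcal{S}=\{t_{\infty}-1\leq\psi\leq t_{\infty}\}$ lies outside $B_{4R}$. For $t\leq1$ put
\[
N(t)=\|\one_{\{t\leq\psi\leq1\}}W\one_{\{t\leq\psi\leq1\}}\| .
\]

\subsection{The Scattering Relation}

\begin{Lem}\label{lsuv}
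If $\|S_{1}-S_{2}\|\to0$ as $h\to0$, then $V_{1}=V_{2}$ on $\mathcal{A}$.
\end{Lem}

\pf We use two known results. First, at an energy which is non-trapping for both potentials, $\liminf\|S_{1}-S_{2}\|<2$ implies that the classical scattering relations coincide \cite[Section 2.1]{N2}; compare \cite{A,I}. Second, let $n\geq3$, and let two smooth conformal metrics have a boundary which is strictly convex for both near a point. If their boundary distance functions agree near that point, then the metrics agree near it \cite[Theorem 1.1]{SUV}.

Suppose that the maximum $t_{0}$ of $\psi$ on $\supp(V_{1}-V_{2})$ is positive, and let it be attained at $x_{0}$. The potentials agree on $\{\psi\geq t_{0}\}$. So near $x_{0}$ the surface $\Sigma=\{\psi=t_{0}\}$ is strictly convex for both Jacobi metrics $\rho_{j}dx^{2}$.

Consider a trajectory which enters $\{\psi<t_{0}\}$ near $x_{0}$, almost tangentially. For either potential it leaves again nearby. Its past and its future lie in $\{\psi>t_{0}\}$, where the two flows coincide, and they go to infinity. Since the scattering relations agree, the two exit points and exit directions agree.

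By the first variation formula, the two boundary distance functions on $\Sigma$ have the same differential near $x_{0}$, off the diagonal. They vanish on the diagonal, so they agree. Hence $V_{1}=V_{2}$ near $x_{0}$, which is a contradiction. \epf

\subsection{Agmon Estimates}

\begin{Lem}\label{lag}
Suppose that $V_{1}=V_{2}$ on $\mathcal{A}$. Then $V_{2}>1$ on $\{\psi<0\}$, and
\[
\beta\leq e^{(-2d+o(1))k}.
\]
If $d>0$, there is $C_{0}$ such that for all small $\sigma>0$,
\[
N(-\sigma)\leq e^{(-2d+C_{0}\sigma^{3/2}+o(1))k}.
\]
\end{Lem}

\pf Since $\nabla V_{2}=\nabla V_{1}$ on $\Gamma$, we have $V_{2}>1$ just inside $\Gamma$. A point of the barrier where $V_{2}\leq1$ would therefore lie in a compact component of $\{V_{2}\leq1\}$. This contradicts Assumption \ref{a2}.

Let $d_{2}$ be the Agmon distance to $\mathcal{A}$ for $V_{2}$. A path has the same length for both potentials until it first meets $\supp(V_{1}-V_{2})$. So $d_{2}\geq d$ on that set.

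We recall Agmon's estimate \cite{Ag,HS}. If $0\leq a<a'$ and $L_{j}(k^{2})u=0$ in $\{d_{j}>a\}$, then
\[
\|u\|_{L^{2}(\{d_{j}\geq a'\})}\leq e^{-(a'-a-o(1))k}\|u\|_{L^{2}(\{d_{j}>a\})}.
\]
For the bound on $\beta$, apply this to $u_{j}[v_{j}]$ with $a=0$ and $a'=d$, and use \eqref{nt}. When $d=0$, \eqref{nt} alone suffices.

On $\{\psi\geq-\sigma\}$ we have $d_{j}\leq C\sigma^{3/2}$. For the bound on $N(-\sigma)$, apply Agmon's estimate to $G_{j}f_{j}$ in \eqref{res}, with $a=C\sigma^{3/2}$. \epf

\subsection{Propagation along the Foliation}

Next we move smallness of $W$ inwards. We do so by a quantitative Runge approximation, obtained by duality as in \cite{RS}. It is essential that the gain be linear in the distance $t_{2}-t_{1}$.

\begin{Lem}\label{lrunge}
There is $\varepsilon_{0}>0$ with the following property. Let $0<\varepsilon\leq\varepsilon_{0}$ and $-1\leq t_{0}<t_{1}<t_{2}\leq1$, and suppose that $V_{1}=V_{2}$ on $\{\psi>t_{0}\}$. Then
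\[
N(t_{2})\leq Ck^{C}\Big(e^{2\varepsilon(t_{\infty}+1)k}\|\one_{\mathcal{S}}W\one_{\mathcal{S}}\|+e^{-\varepsilon(t_{2}-t_{1})k}N(t_{0})\Big).
\]
\end{Lem}

\pf The symbol $p_{\varepsilon}=p_{1}(x,\xi+i\varepsilon\nabla\psi)-1$ has real part $p_{1}-1-\varepsilon^{2}|\nabla\psi|^{2}$ and imaginary part $\varepsilon H_{p_{1}}\psi$. On its zero set over $\{\psi\leq t_{\infty}\}$ we have
\[
\{\Re p_{\varepsilon},\Im p_{\varepsilon}\}=\varepsilon\big(H_{p_{1}}^{2}\psi+\mathcal{O}(\varepsilon^{2})\big).
\]
For small $\varepsilon$ this is positive, by Assumption \ref{a1} and compactness. This is H\"ormander's condition, and the semi-classical Carleman estimate \cite[Theorem 7.5]{Z} gives
\[
\|e^{\varepsilon k\psi}v\|\leq Ck^{-3/2}\|e^{\varepsilon k\psi}L_{1}(k^{2})v\|,\qquad v\in C_{c}^{\infty}(\{\psi<t_{\infty}\}).
\]

Let $f$ be supported in $\{t_{2}\leq\psi\leq1\}$, with $\|f\|=1$. By duality there is a solution of $L_{1}(k^{2})w=f$ in $U=\{t_{0}<\psi<t_{\infty}\}$ with $\|e^{-\varepsilon k\psi}w\|\leq Ce^{-\varepsilon kt_{2}}$. Take $\chi\in C_{c}^{\infty}(U)$ equal to $1$ on $\{t_{1}\leq\psi\leq t_{\infty}-1\}$. Then
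\[
L_{1}(k^{2})(\chi w)=f-f'-f'',
\]
where $f'$ is supported in $\{t_{0}\leq\psi\leq t_{1}\}$, $f''$ is supported in $\mathcal{S}$, and
\[
\|f'\|\leq Cke^{-\varepsilon(t_{2}-t_{1})k},\qquad\|f''\|\leq Cke^{\varepsilon(t_{\infty}+1)k}.
\]
Since $L_{1}=L_{2}$ on $U$, both $G_{1}$ and $G_{2}$ map $f-f'-f''$ to $\chi w$. Hence $W(f-f')=Wf''$. For two such functions $f_{1},f_{2}$, the symmetry of $W$ gives
\[
\langle Wf_{1},f_{2}\rangle=\langle Wf_{1}'',f_{2}''\rangle+\langle Wf_{1}',f_{2}\rangle+\langle Wf_{1},f_{2}'\rangle-\langle Wf_{1}',f_{2}'\rangle .
\]
The lemma follows. \epf

\section{Proof of Main Theorem}\label{sproof}

\pf The inequality $\leq$ in \eqref{main} follows from unitarity if $d=0$. If $d>0$, it follows from \eqref{SB} and Lemma \ref{lag}. The equivalence of (a) and (b) is a restatement of \eqref{main}.

It remains to derive a contradiction from the hypothesis that, for some $\delta>d$,
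\[
\|S_{1}-S_{2}\|\leq e^{-2\delta k}\qquad\text{for all large }k .
\]

\medskip\noindent{\bf Step 1. The allowed region.}
By Lemma \ref{lsuv}, $V_{1}=V_{2}$ on $\mathcal{A}$. Lemma \ref{lfar} with $\Lambda=4R$, together with Lemma \ref{lag}, gives $\eta>0$ such that $\|\one_{\mathcal{S}}W\one_{\mathcal{S}}\|\leq e^{-(2d+2\eta)k}$. Fix $\varepsilon\leq\varepsilon_{0}$ with $2\varepsilon(t_{\infty}+1)\leq\eta$. Lemma \ref{lrunge} becomes
\begin{equation}\label{prop}
N(t_{2})\leq Ck^{C}\Big(e^{-(2d+\eta)k}+e^{-\varepsilon(t_{2}-t_{1})k}N(t_{0})\Big).
\end{equation}

\medskip\noindent{\bf Step 2. The turning surface.}
We prove that $V_{1}=V_{2}$ near $\Gamma$, so that $d>0$.

Let $s$ be the signed Euclidean distance to $\Gamma$, positive in the barrier. Apply \eqref{prop} with $t_{0}=0$ and $t_{1}=t_{2}/2$, and use \eqref{nt}. This gives $N(t)\leq Ck^{C}e^{-\varepsilon tk/2}$ for each $t\in(0,1]$. Hence there is $\mu\in(0,1]$, {\it independent of} $r$, such that for each small $r>0$,
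\begin{equation}\label{gain}
\|\one_{\{-2r\leq s\leq-r\}}W\one_{\{-2r\leq s\leq-r\}}\|\leq Ck^{C}e^{-5\mu rk}.
\end{equation}
We work in the layer $\Omega=\{|s|<3r\}$, where $r\ll\mu^{2}$ will be fixed below. The constants $C_{1},C_{2},\dots$ in this step are independent of $r$ and $\mu$. On $\Omega$ we have $|\rho_{j}|\leq b=C_{1}r$.

\medskip\noindent{\it A Carleman estimate in the layer.}
For large $K$ put
\[
\tau=\mu K,\qquad Z=32K^{2},\qquad\Theta=C_{2}\mu^{-2},\qquad\Phi=\tau\big(-s+\tfrac{1}{2}\Theta s^{2}\big),
\]
where $C_{2}$ is large. We take $r$ so small that $3\Theta r\leq1/2$ and $Zb\leq\tau^{2}$. Since $|\nabla s|=1$, we have on $\Omega$
\[
\tfrac{1}{2}\tau\leq|\nabla\Phi|\leq\tfrac{3}{2}\tau,\qquad\nabla^{2}\Phi\geq-C_{3}\tau,\qquad4\nabla^{2}\Phi(\nabla\Phi,\nabla\Phi)\geq\Theta\tau^{3},
\]
with $C_3$ independent of $C_2$. Also $\Delta^{2}\Phi=\mathcal{O}(\Theta\tau)$.

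For $|z|\leq Z$, the definition of $X$ gives $\|\nabla w\|^{2}\leq\|Xw\|\|w\|+4\tau^{2}\|w\|^{2}$. For large $K$, the negative terms in \eqref{carl} which come from $\nabla^{2}\Phi$ and from $z$ are therefore bounded by
\[
C_{4}\mu^{-2}\big(\tau\|\nabla w\|^{2}+\tau^{3}\|w\|^{2}\big)\leq\|Xw\|^{2}+C_{5}\mu^{-2}\tau^{3}\|w\|^{2}.
\]
Here $C_{5}$ does not depend on $C_{2}$. If $C_{2}\geq4C_{5}$, the hypothesis of Lemma \ref{lhol} holds for both $\rho_{1}$ and $\rho_{2}$, with $m^{2}=\Theta\tau^{3}/2$. The constant $\gamma$ of that lemma then satisfies
\begin{equation}\label{gam}
\gamma^{2}\leq C_{6}r^{2}K/\mu .
\end{equation}

\medskip\noindent{\it Harmonic functions peaking at a point of $\Gamma$.}
We use a Kelvin transform, as in \cite{DKSU}. Fix $x_{0}\in\Gamma$ and put $\omega_{0}=\nabla s(x_{0})$. Choose $a>0$ so small that the point $x_{*}=x_{0}-a\omega_{0}$ satisfies $s(x_{*})=-a$. We assume $6r<a$.

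Let $y=(y',y_{n})$ be the coordinates given by the inversion $x\mapsto a^{2}(x-x_{*})/|x-x_{*}|^{2}$, followed by a Euclidean motion chosen so that
\[
y_{n}=a-a^{2}\,\omega_{0}\cdot(x-x_{*})/|x-x_{*}|^{2}.
\]
Then $y_{n}(x_{0})=0$. Since $s$ is $1$-Lipschitz, $|x-x_{*}|\geq a+s$. Thus on $\Omega$,
\begin{equation}\label{yn}
y_{n}\geq\frac{as}{a+s}\geq s-\frac{2s^{2}}{a}.
\end{equation}
Fix $\xi\in\R^{n-1}$ and a unit vector $\omega\in\R^{n-1}$ orthogonal to $\xi$. For $\tau>|\xi|$, the functions
\[
\phi_{j}=|x-x_{*}|^{2-n}\exp\Big(\tfrac{i}{2}\xi\cdot y'+(-1)^{j}i\big(\tau^{2}-\tfrac{1}{4}|\xi|^{2}\big)^{1/2}\omega\cdot y'-\tau y_{n}\Big),\quad j=1,2,
\]
are harmonic in $\Omega$. By \eqref{yn}, $\|e^{-\Phi}\phi_{j}\|\leq Ce^{18\tau r^{2}/a}$.

Lemma \ref{lhol} gives solutions of $L_{j}(z)u_{j}(z)=0$ in $\Omega$ with $u_{j}(0)=\phi_{j}$. We have \eqref{gam} and $\tau\Theta s^{2}\leq9C_{2}r^{2}K/\mu$. Hence
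\begin{equation}\label{ub}
\|e^{\tau s}u_{j}(k^{2})\|_{L^{2}(\Omega)}\leq Ce^{\ell K}\quad\text{for }|k|\leq4K,\qquad\ell=C_{7}r^{2}/\mu .
\end{equation}
The loss $\ell$ is quadratic in $r$, while the gain in \eqref{gain} is linear. We now fix $r$ so small that $4\ell\leq\theta\mu r$, with $\theta$ from \eqref{two}.

\medskip\noindent{\it Continuation to $k=0$.}
Take $\chi\in C_{c}^{\infty}(\{|s|<2r\})$ equal to $1$ on $\{|s|\leq r\}$, and put
\[
F(k)=\int\chi^{2}(V_{1}-V_{2})\,u_{1}(k^{2})\,u_{2}(k^{2}).
\]
The difference $V_{1}-V_{2}$ is supported in $\{s\geq0\}$. So \eqref{ub} gives $|F(k)|\leq Ce^{2\ell K}$ for $|k|\leq4K$.

Now let $k\in[K,2K]$. By \eqref{cut}, $\chi u_{j}=G_{j}f_{j}+G_{j}g_{j}$, where $f_{j}$ is supported in $\{-2r\leq s\leq-r\}$ and $g_{j}$ in $\{r\leq s\leq2r\}$. By \eqref{ub},
\[
\|f_{j}\|\leq CKe^{(\ell+2\mu r)K},\qquad\|g_{j}\|\leq CKe^{(\ell-\mu r)K}.
\]
Insert $G_{j}f_{j}=\chi u_{j}-G_{j}g_{j}$ into \eqref{res}. Using \eqref{nt} and the bound $\|\chi u_{j}\|_{L^{2}(\{s\geq0\})}\leq Ce^{\ell K}$, we find
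\[
F(k)=-k^{-2}\langle Wf_{2},f_{1}\rangle+\mathcal{O}\big(K^{C}e^{(2\ell-\mu r)K}\big).
\]
By \eqref{gain}, the first term is also $\mathcal{O}(K^{C}e^{(2\ell-\mu r)K})$. Thus \eqref{two} yields
\[
|F(0)|\leq CK^{C}e^{(2\ell-\theta\mu r)K}\leq Ce^{-\theta r\tau/3}.
\]

On the other hand,
\[
F(0)=\int f(y)\,e^{i\xi\cdot y'-2\tau y_{n}}\,dy,
\]
where $f$ is $\chi^{2}(V_{1}-V_{2})$ times a smooth positive function. The function $f$ is independent of $\tau$ and $\xi$. By \eqref{yn} it has compact support in $\{y_{n}\geq0\}$. Lemma \ref{llap} shows that $\int f(y',y_{n})e^{i\xi\cdot y'}dy'=0$ for $y_{n}<\theta r/6$. This holds for every $\xi$, so $f=0$ for $y_{n}<\theta r/6$. Hence $V_{1}=V_{2}$ near $x_{0}$, as claimed.

\medskip\noindent{\bf Step 3. The barrier.}
By Step 2, $V_{1}=V_{2}$ on $\{\psi>-3\sigma\}$ for all small $\sigma>0$. Apply \eqref{prop} with $(t_{0},t_{1},t_{2})=(-3\sigma,-2\sigma,-\sigma)$, and bound $N(-3\sigma)$ by Lemma \ref{lag}. Fix $\sigma$ so small that $C_{0}(3\sigma)^{3/2}<\varepsilon\sigma$. We obtain $T>d$ such that
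\begin{equation}\label{beyond}
N(-\sigma)=\mathcal{O}(k^{-2}e^{-2Tk}).
\end{equation}

Let now $\Omega=\{\psi<-\sigma/2\}$. This set has smooth boundary, and $q_{j}=V_{j}-1$ is positive on $\overline{\Omega}$. Given $g_{j}\in C^{\infty}(\partial\Omega)$, let $u_{j}$ solve $(-\Delta+k^{2}q_{j})u_{j}=0$ in $\Omega$ with boundary value $g_{j}$. By the maximum principle, $u_{j}$ is bounded uniformly in $k$.

Take $\chi\in C_{c}^{\infty}(\Omega)$ equal to $1$ on $\{\psi\leq-\sigma\}$. By \eqref{cut}, $\chi u_{j}=G_{j}f_{j}$, where $f_{j}$ is supported in $\{-\sigma\leq\psi\leq0\}$ and $\|f_{j}\|\leq Ck$. Green's formula, \eqref{res} and \eqref{beyond} give
\[
\langle(\mathcal{N}_{1}(k)-\mathcal{N}_{2}(k))g_{1},g_{2}\rangle=k^{2}\int_{\Omega}(V_{1}-V_{2})u_{1}u_{2}=-\langle Wf_{2},f_{1}\rangle=\mathcal{O}(e^{-2Tk}).
\]
By Lemma \ref{lbc}, $V_{1}=V_{2}$ on the open set $\Omega_{1}^{T}$.

By the definition of $d$, some point of $\supp(V_{1}-V_{2})$ is joined to $\mathcal{A}$ by a path of Agmon length less than $T$. That path crosses $\partial\Omega$, so the point lies in $\Omega_{1}^{T}$. This contradiction completes the proof. \epf

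\section{Applications}\label{sappl}

We now apply the lemmas of Section \ref{sprel} to potentials which satisfy no geometric condition. Here $n\geq2$.

\subsection{Trapping Energy Levels and Wells}

\begin{Th}\label{ttrap}
For all $R,M_{0},\lambda>0$ there are $\kappa,C,h_{1}>0$ with the following property. Let $V_{1},V_{2}$ be real, supported in $B_{R}$, with Lipschitz constants at most $M_{0}$. If $0<h_{0}\leq h_{1}$ and
\[
\|S_{1}(\lambda,h)-S_{2}(\lambda,h)\|\leq e^{-\kappa/h}\qquad\text{for all }h\in[h_{0}/2,h_{0}],
\]
then $\|V_{1}-V_{2}\|_{L^{2}}\leq Ch_{0}$. In particular, if $V_{1}\neq V_{2}$, then
\[
\limsup_{h\to0}\,h\log\|S_{1}(\lambda,h)-S_{2}(\lambda,h)\|\geq-\kappa .
\]
\end{Th}

Unlike \cite{NUW}, the theorem uses a band of values of $h$. In return the required accuracy is $e^{-\kappa/h}$, and the Main Theorem shows that this order cannot be improved.

\pf All constants below depend only on $n$, $R$ and $M_{0}$, after the normalization $\lambda=1$. Let $\Omega=B_{7R}$ and $\Phi=\tau|x-x_{*}|^{2}/2$, where $|x_{*}|=8R$. Then $\nabla^{2}\Phi=\tau I$ and $R\tau\leq|\nabla\Phi|\leq15R\tau$ on $\Omega$. So \eqref{carl} gives
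\begin{equation}\label{carl2}
R\tau^{3/2}\|e^{\Phi}v\|\leq\|e^{\Phi}L_{j}(z)v\|\qquad\text{for }v\in C_{c}^{\infty}(\Omega),\ \tau^{2}\geq C|z| .
\end{equation}
Fix $\chi\in C_{c}^{\infty}(B_{6R})$ equal to $1$ on $B_{5R}$, and put $\mathcal{S}=\{4R\leq|x|\leq7R\}$.

We first need Burq's bound $\|\one_{B_{R}}G_{j}\one_{B_{R}}\|\leq e^{Ck}$ \cite{Bu}. We recall its proof, to see that $C$ is uniform. Let $f$ be supported in $B_{R}$, and put $w=G_{j}f$ and $w_{0}=\one_{B_R}w$. Then $w=G_{0}f_{0}$, where $f_{0}=f-k^{2}V_{j}w$. Applying \eqref{carl2} to $\chi w$ gives
\[
\|w_{0}\|\leq e^{Ck}\big(\|f\|+\|w\|_{L^{2}(\mathcal{S})}\big).
\]
Since $V_{j}$ is real,
\[
c_{n}k^{n-2}\|E^{*}f_{0}\|^{2}=\Im\int w\bar{f}_{0}=\Im\int w\bar{f}\leq\|f\|\|w_{0}\|,\qquad c_{n}>0 .
\]
Apply Lemma \ref{lherg} to the free waves $G_{0}\varphi$ with $\varphi\in L^{2}(\mathcal{S})$. By duality,
\[
\|w\|_{L^{2}(\mathcal{S})}\leq e^{C_{\Lambda}k}\big(\|f\|\|w_{0}\|\big)^{1/2}+C(e/4)^{\Lambda k}\big(\|f\|+k^{2}\|w_{0}\|\big).
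\]
For large $\Lambda$ the terms with $w_{0}$ can be absorbed, and the bound follows. In particular $\beta\leq e^{C_{0}k}$.

Let $K=1/h_{0}$ and $|\xi|\leq K$. We use Lemma \ref{lhol} and \eqref{carl2} with $Z=32K^{2}$ and $\tau=CK$, so that $\gamma^{2}\leq CK$. As $\phi$ we take the two factors in \eqref{cal}. We obtain solutions $u_{j}(z)$ in $\Omega$ with
\[
u_{1}(0)u_{2}(0)=e^{-i\xi\cdot x},\qquad\|u_{j}(k^{2})\|\leq e^{CK}\quad\text{for }|k|\leq4K .
\]
Thus $F(k)=\int(V_{1}-V_{2})u_{1}(k^{2})u_{2}(k^{2})$ is bounded by $e^{C_{1}K}$ on that disc.

For $k\in[K,2K]$ put $f_{j}=[-\Delta,\chi]u_{j}$. By \eqref{res} and \eqref{cut}, $F(k)=-k^{-2}\langle Wf_{2},f_{1}\rangle$. Lemma \ref{lfar} then gives
\[
|F(k)|\leq e^{C_{2}K}\Big(e^{C_{\Lambda}K}e^{-\kappa K}+(e/4)^{\Lambda K}\Big),
\]
with $C_{2}$ independent of $\Lambda$. Choose first $\Lambda$ and then $\kappa$ so large that \eqref{two} yields $|F(0)|\leq e^{-K}$.

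We have shown that the Fourier transform of $V_{1}-V_{2}$ is bounded by $e^{-K}$ for $|\xi|\leq K$. Since $V_{1}-V_{2}$ is bounded in $H^{1}$, we conclude that $\|V_{1}-V_{2}\|\leq CK^{n/2}e^{-K}+C/K\leq Ch_{0}$. \epf

\subsection{Energy Levels above the Potential}

Above the potential, causality removes the constant $\kappa$. The next result covers the setting of the inverse theorem of \cite{A} without simplicity and without non-trapping, at the price of exponentially accurate data.

\begin{Th}\label{tabove}
Let $V_{1}\neq V_{2}$ be real, Lipschitz and compactly supported, and let $\lambda>\max V_{j}$ for $j=1,2$. Then
\[
\limsup_{h\to0}\,h\log\|S_{1}(\lambda,h)-S_{2}(\lambda,h)\|=0 .
\]
\end{Th}

\pf By unitarity the upper limit is at most $0$. Suppose that it is negative. For real $g_{1},g_{2}\in L^{2}(\mathbb{S}^{n-1})$ put $a(k)=\mathcal{B}(Eg_{1},Eg_{2})$.

Since $\rho_{j}\geq c>0$, the operator $G_{j}$ extends holomorphically to $\Im k>0$. Taking the imaginary part of $\bar{k}\int\bar{u}\,L_{j}(k^{2})u$ gives $\|G_{j}\|\leq C/(|k|\Im k)$ there. So
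\[
F(k)=(k+i)^{-4}e^{2iRk}a(k)
\]
is holomorphic in $\Im k>0$, with $|F(k)|\leq C(1+(\Im k)^{-2})$. It is continuous up to the real axis, by the limiting absorption principle and by a Neumann series near $k=0$. On the real axis $a(-k)=\overline{a(k)}$, so $F$ decays exponentially there by \eqref{SB}.

For $k_{0}\in\R$, apply the maximum principle to $((k-k_{0})^{2}-1)^{2}F(k)$ on the rectangle $|\Re k-k_{0}|\leq1$, $0\leq\Im k\leq1$. This shows that $F$ is bounded in the half-plane. A nonzero bounded holomorphic function in the half-plane satisfies $\int_{\R}(1+k^{2})^{-1}\log|F|\,dk>-\infty$. Hence $F=0$.

By \eqref{SB}, $S_{1}=S_{2}$ for all $h$. Theorem \ref{ttrap} now gives $V_{1}=V_{2}$, a contradiction. \epf

\end{document}
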